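\documentclass[english,10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\newcommand{\p}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oU}{\overline{U}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[]{SMOOTH RATIONALLY CHAIN CONNECTED THREEFOLDS WHICH ARE NOT RATIONALLY CONNECTED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct a smooth simply connected projective threefold which is rationally chain connected, although a general point lies on only four rational curves. Hence the theorem of Koll\'ar, Miyaoka and Mori that smooth rationally chain connected varieties are rationally connected does not extend to positive characteristic, even if inseparable families of curves are allowed. A second construction, governed by pluri-forms, gives a threefold which is fibred over $\p^1$, has unirational general fibres and a section, and is not rationally connected.
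\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A projective variety is rationally connected if two general points lie on an irreducible rational curve, and rationally chain connected if they lie on a connected union of rational curves. In characteristic zero the two notions agree for smooth varieties, by a theorem of Koll\'ar, Miyaoka and Mori, see \cite[Thm. 2.1]{KMM92} and \cite[Thm. IV.3.10]{Kol96}. Their proof smooths a chain into a very free curve, and the existence of such a curve forces all pluri-forms, \textit{i.e.} all sections of $(\Omega^1_X)^{\otimes m}$ with $m>0$, to vanish, see \cite[Cor. IV.3.8]{Kol96}. On singular varieties reflexive pluri-forms can appear, see \cite[Example 3.7]{GKP12}. Ou \cite{Ou13} classified the complex rationally connected surfaces with canonical singularities on which they do. Each one is the quotient, by a finite group acting freely in codimension one, of a surface fibred over a curve of positive genus. As a consequence, the complete rational curves in the smooth locus all lie in fibres. This constraint disappears on a resolution.

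In characteristic $p>0$, even a smooth unirational variety can carry pluri-forms, so one cannot expect very free curves. There is also a smooth Fano fourfold which is not separably rationally connected \cite{WW26}. These examples leave open whether chains can always be replaced by irreducible curves, moving in possibly inseparable families. The question matters because the general existence theorems in characteristic $p$ only produce chains. This is so for smooth Fano varieties \cite[Thm. V.2.13]{Kol96} and for globally $F$-regular varieties \cite{JLR26}; the introduction of \cite{JLR26} discusses the gap. To our knowledge, no smooth projective variety was known to be rationally chain connected without being rationally connected. We give two methods to construct such varieties (see Construction \ref{const-lang} and Construction \ref{const-quot}). Both work over any algebraically closed field $k$ of characteristic $p>0$.

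\begin{const}\label{const-lang}
Take a general intersection of two quadrics $\oU\subseteq\p^5$ and a general hyperplane $H$. Put $U=\oU\setminus H\subseteq \A^5$.
\begin{enumerate}
\item[(i)] If $p$ is odd, let $N=5$ and let $e:U\to\A^N$ be the inclusion. If $p=2$, let $N=15$ and let $e:U\to \A^N$ be given by the functions $x_i$ and $x_ix_j$, $i<j$.
\item[(ii)] Choose a power $q$ of $p$ with $q>N2^N$. Let $\lambda:\A^N\to\A^N$ be the Lang isogeny $(z_i)\mapsto (z_i^q-z_i)$, and let $X_1^\circ$ be a connected component of $\lambda^{-1}(e(U))$. It is a finite \'etale cover of $U$.
\item[(iii)] Let $X_1$ be a smooth projective compactification of $X_1^\circ$.
\end{enumerate}
\end{const}

\begin{thm}\label{main-thm}
The threefold $X_1$ of Construction \ref{const-lang} has finite fundamental group. Let $X$ be its universal cover, and let $X^\circ\subseteq X$ be the preimage of $X_1^\circ$. Then $X$ is a smooth simply connected projective threefold with the following properties.
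\begin{enumerate}
\item[(1)] Two general points of $X$ are joined by a chain of three rational curves.
\item[(2)] Every point of $X^\circ$ lies on at most four rational curves of $X$, and a general point lies on exactly four.
\end{enumerate}
In particular, $X$ is rationally chain connected and is not rationally connected.
\end{thm}

The products $X\times\p^{n-3}$ give examples in every dimension $n\geqslant 3$. The failure in Theorem \ref{main-thm} is complete: the chains in (1) have their nodes at general points, so every proper birational model of $X$ is rationally chain connected, and yet no rational curve through a point of $X^\circ$ moves while fixing that point. The reason is that lines of $U$ become cosets of subgroups of $\G_a^N$, and cosets remain rational under isogenies. We show that every other rational curve is destroyed. The tool is Theorem \ref{thm-jets}, which applies to any subvariety of affine space.

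The second construction has the same shape as \cite[Construction 1.6]{Ou13}. We replace the fibre $\p^1$ by a unirational surface with many pluri-forms, and the constraint on rational curves then survives on a resolution.

\begin{const}\label{const-quot}
Let $q\geqslant 4$ be a power of $p$, and let
$$D=\Big\{(x,y)\in\p^2\times\p^2\ \Big|\ \sum x_iy_i^q=\sum x_i^qy_i=0\Big\}.$$
The involution $\sigma(x,y)=(y,x)$ of $D$ has as fixed locus the Fermat curve $\Gamma=\{\sum x_i^{q+1}=0\}$. Take a separable double cover $C\to\p^1$, where $C$ is a smooth projective curve of positive genus, and let $\iota$ be its involution. Let $X'$ be a projective resolution of $(D\times C)/\langle\sigma\times\iota\rangle$ which is an isomorphism over the smooth locus, and let $\pi:X'\to\p^1$ be the induced fibration. Each $\gamma\in\Gamma$ gives a section $s_\gamma$ of $\pi$, the strict transform of $(\{\gamma\}\times C)/\iota$.
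\end{const}

\begin{thm}\label{quot-thm}
In Construction \ref{const-quot}, the general fibres of $\pi$ are smooth unirational surfaces, and every rational curve of $X'$ is either contained in a fibre or equal to some $s_\gamma$. Hence $X'$ is rationally chain connected and is not rationally connected. If $p$ is odd, then $H^0(X',(\Omega^1_{X'})^{\otimes 2})\neq\{0\}$.
\end{thm}

Over $\mathbb C$, a fibration over $\p^1$ with rationally connected general fibres has a rationally connected total space \cite{GHS03}. In characteristic $p$, sections exist if the fibres are separably rationally connected \cite{dJS03}, and exist after a Frobenius base change if they are normal and freely rationally connected \cite{She09}. Gounelas \cite{Gou12} gave a threefold whose maximal rationally chain connected quotient is rationally connected but which has infinite fundamental group; such a threefold is not rationally chain connected. Theorem \ref{quot-thm} shows that rational connectedness of the total space can fail even when there is a section.

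We use several ideas from earlier work. Constraining rational curves by symmetric differentials goes back to Bogomolov. Church \cite{Chu25} used it in characteristic $p$ to find simply connected supersingular surfaces which are not uniruled. The surface $D$ is one of Shimada's Frobenius incidence varieties \cite{Shi12}, and subsheaves of the cotangent bundles of these varieties are used in \cite[\S 6]{St26} to show that they are not separably rationally connected. The separation of variables over $k(t^q)$ in \S\ref{sec-lang} is in the spirit of \cite{SV86} and \cite{AV92}.

Our examples do not decide whether smooth Fano varieties are rationally connected in characteristic $p$, nor whether the two notions agree for smooth surfaces.

\section{Notation and outline of paper}\label{sec-not}

The ground field $k$ is algebraically closed of characteristic $p>0$, and $q$ is a power of $p$. A rational curve is an irreducible curve of geometric genus zero. A line of an affine variety is an affine line contained in it.

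For a proper variety $X$, a \textit{generic pair} is a geometric point of $X\times X$ lying over the generic point. The variety is rationally connected (resp. rationally chain connected) if a generic pair lies on a rational curve (resp. on a connected union of rational curves). In the first case, the rational curves through a general $k$-point sweep out a dense subset. In the second case, by specialisation, any two points over any algebraically closed extension of $k$ lie on a connected union of rational curves. See \cite[\S IV.3]{Kol96}.

We will use two general results. A quasi-projective threefold over $k$ has a projective resolution of singularities which is an isomorphism over the smooth locus \cite{CP08,CP09}. This provides the smooth models in both constructions. A smooth projective rationally chain connected variety has finite \'etale fundamental group, see \cite[Thm. 4.13]{Kol95} and \cite{CL03}.

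Let $K=k(t)$, let $\oK$ be an algebraic closure, and let $R=\oK[\varepsilon]/(\varepsilon^q)$. We denote by
$$\tau:K\to R,\qquad \tau(f)=f(t+\varepsilon)=f+\varepsilon f'+\cdots$$
the Taylor homomorphism. It restricts to the natural inclusion on $k(t^q)$. We apply $\tau$, the derivative and the $q$-th power to vectors coordinate by coordinate. The \textit{degree} of $z\in K^N$ is the degree of the morphism $\p^1\to\p^N$ which it defines.

Let $x\in K^n$, and let $B\subseteq\oK^n$ be a linear subspace with $x'\notin B$. Then the $R$-point $\tau(x)$ induces a closed immersion
\begin{equation}\label{eq-imm}
\Spec R\hookrightarrow \A^n_{\oK}/B.
\end{equation}
Indeed, a linear form which vanishes on $B$ and not on $x'$ pulls back to a generator of the $\oK$-algebra $R$. In particular, \eqref{eq-imm} does not factor through a finite subscheme of length less than $q$.

If $F$ is a polynomial of degree at most two, its \textit{polar form} is the symmetric bilinear form $b$ such that
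\begin{equation}\label{eq-polar}
F(u+\alpha+\beta)-F(u+\alpha)-F(u+\beta)+F(u)=b(\alpha,\beta).
\end{equation}
If $Q$ is the quadratic part of $F$, then $b(\alpha,\alpha)=2Q(\alpha)$.

In \S\ref{sec-lang} we study rational curves on Lang covers of arbitrary affine varieties. In \S\ref{sec-quad} we work out what this gives for an intersection of two quadrics. Theorem \ref{main-thm} is proved in \S\ref{sec-main}. Theorem \ref{quot-thm} is proved in \S\ref{sec-quot}, which is independent of the three sections before it.

\section{Rational curves on Lang covers}\label{sec-lang}

The following theorem says that if a rational curve in $V\subseteq\A^N$ lifts to a rational curve under the Lang isogeny, then a long jet of it can be translated along a curve without leaving $V$.

\begin{thm}\label{thm-jets}
Let $V\subseteq\A^N_k$ be a closed subscheme defined by polynomials of degree at most $d$, where $d\geqslant1$, and assume that $q>Nd^N$. Let $z\in K^N$ be non-constant, and assume that $v=z^q-z$ belongs to $V(K)$. Then there is an irreducible closed curve $Y\subseteq V_{\oK}$ through $v$ such that
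$$y+\tau(v)-v\in V(R)\quad\text{for every } y\in Y(\oK).$$
\end{thm}

We first record a form of B\'ezout's inequality.

\begin{lemma}\label{lem-bezout}
Let $W\subseteq\A^N_K$ be defined by polynomials in $k[t][T_1,\dots,T_N]$ of degree at most $a$ in $t$ and at most $d$ in $T$. If $w\in W(K)$ is an isolated point of $W$, then $\deg w\leqslant Nad^{N-1}$.
\end{lemma}

\begin{proof}
Homogenise the equations to sections of $\sL=\sO(a,d)$ on $\p^1\times\p^N$. The graph of $w$ is an irreducible component of their common zero locus. Start with $Z_0=\p^1\times\p^N$. If $i<N$ and $Z_i$ is an irreducible subvariety of codimension $i$ containing the graph, then one of the sections does not vanish on $Z_i$. Let $Z_{i+1}$ be a component of its divisor on $Z_i$ which contains the graph. Then $Z_N$ is the graph. Since $\sL$ and $\sO(0,1)$ are nef,
$$\deg w=Z_N\cdot\sO(0,1)\leqslant Z_{N-1}\cdot\sL\cdot\sO(0,1)\leqslant\cdots\leqslant\sL^N\cdot\sO(0,1)=Nad^{N-1}.\qedhere$$
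\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-jets}]
Let $h=\deg z>0$. Write $z=(P_1/P_0,\dots,P_N/P_0)$, where the $P_i\in k[t]$ have degree at most $h$. For each defining polynomial $G$ of $V$, the polynomial $P_0^d\,G(T-z)\in k[t][T]$ has degree at most $dh$ in $t$ and at most $d$ in $T$. We sort its terms by the exponent of $t$ modulo $q$:
\begin{equation}\label{eq-split}
P_0^d\,G(T-z)=\sum_{j=0}^{q-1}t^j\,G_j(t,T),\qquad G_j\in k[t^q][T].
\end{equation}
The $G_j$ satisfy the same degree bounds. Let $W\subseteq\A^N_K$ be the common zero scheme of all the $G_j$, for all $G$.

Put $w=z^q$. Then $G(w-z)=0$, and $G_j(t,w)\in k(t^q)$ for every $j$. Since $1,t,\dots,t^{q-1}$ are linearly independent over $k(t^q)$, we obtain $w\in W(K)$. On the other hand,
$$\deg w=qh>Nd^Nh.$$
By Lemma \ref{lem-bezout} with $a=dh$, the point $w$ is not isolated in $W$. Choose an irreducible closed curve $W_1\subseteq W_{\oK}$ through $w$.

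Let $w_1\in W_1(\oK)$. Apply to \eqref{eq-split} the homomorphism $k[t][T]\to R$ given by $t\mapsto t+\varepsilon$ and $T\mapsto w_1$. As $(t+\varepsilon)^q=t^q$, we get
$$\tau(P_0)^d\,G(w_1-\tau(z))=\sum_j(t+\varepsilon)^jG_j(t,w_1)=0.$$
Since $\tau(P_0)$ is a unit, $w_1-\tau(z)\in V(R)$. Reducing modulo $\varepsilon$ shows that the curve $Y=W_1-z$ lies in $V_{\oK}$, and it passes through $w-z=v$. Finally $\tau(w)=w$, so that $\tau(v)-v=z-\tau(z)$. For $y=w_1-z$ this gives
$$y+\tau(v)-v=w_1-\tau(z)\in V(R).\qedhere$$
\end{proof}

In the opposite direction, cosets always lift.

\begin{lemma}\label{lem-coset}
Over an algebraically closed extension of $k$, let $Z\subseteq\A^N$ be a coset of a closed subgroup isomorphic to $\G_a$. Then every connected component of $\lambda^{-1}(Z)$ is isomorphic to $\A^1$.
\end{lemma}

\begin{proof}
The map $\lambda$ is a finite \'etale surjective homomorphism. Hence $\lambda^{-1}(Z)$ is a coset of a smooth closed subgroup of dimension one. The identity component of this subgroup is smooth, connected, unipotent and one-dimensional, so it is isomorphic to $\G_a$.
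\end{proof}

\section{Intersections of two quadrics}\label{sec-quad}

In the first subsection we recall the geometry of lines on $\oU$ and specify what \textit{general} means in Construction \ref{const-lang}. In the second we determine the jets which can be translated as in Theorem \ref{thm-jets}.

\subsection{Some properties of lines}\label{sec-lines}

Let $\oU\subseteq\p^5$ be a smooth intersection of two quadrics.

\begin{lemma}\label{lem-lines}
The following statements hold over every algebraically closed extension of $k$.
\begin{enumerate}
\item[(1)] The scheme of lines on $\oU$ is isomorphic to an abelian surface.
\item[(2)] For every $P\in\oU$, the scheme of lines on $\oU$ through $P$ is the intersection of two conics in the plane of tangent directions at $P$. It is finite of length four.
\item[(3)] If there are four distinct lines through $P$, then any three of their directions are linearly independent.
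\end{enumerate}
\end{lemma}

\begin{proof}
(1) See \cite{Rei72} for odd $p$, and \cite[\S 4]{BW23} for arbitrary $p$.

(2) In affine coordinates centred at $P$, the directions of lines are the common zeros of the linear parts and of the quadratic parts of the two equations. The linear parts cut out the plane of tangent directions. If the two conics in this plane had a common component, then $\oU$ would contain a surface of degree at most two. But $\mathrm{Pic}\,\oU$ is generated by $\sO(1)$ by \cite[Exp. XII, Cor. 3.7]{SGA2}, so the degree of every surface in $\oU$ is divisible by four.

(3) A line through three of the four points would be a common component of the two conics.
\end{proof}

By (2), the universal line is finite and flat of degree four over $\oU$. It is \'etale over the open set $\oU_0$ of points which lie on four distinct lines. We impose the following conditions.
\begin{enumerate}
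\item[(a)] $\oU$ is smooth and $\oU_0$ is not empty.
\item[(b)] If $p$ is odd, then $\oU\cap H$ is smooth, and $H$ contains no singular point of any quadric of the pencil defining $\oU$.
\end{enumerate}
Condition (a) holds for a general pair of quadrics through a fixed point, because the two conics in Lemma \ref{lem-lines} can be prescribed arbitrarily. For (b), recall that when $p$ is odd, an intersection of two quadrics in $\p^n$ is smooth of codimension two if and only if the discriminant of the pencil has $n+1$ distinct roots. In this case the two forms can be diagonalised simultaneously, and each singular member has corank one, see \cite[Prop. 2.1]{Rei72}. Thus $H$ only has to be transversal to $\oU$ and to avoid six points.

Let $F_1,F_2$ be affine equations of $U\subseteq\A^5$, with quadratic parts $Q_1,Q_2$ and polar forms $b_1,b_2$. If $p$ is odd, by (b) we can choose the basis of the pencil and a linear system of coordinates so that
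\begin{equation}\label{eq-diag}
Q_1=\sum_{j=1}^5x_j^2,\qquad Q_2=\sum_{j=1}^5a_jx_j^2,\qquad\text{with } a_1,\dots,a_5 \text{ distinct.}
\end{equation}

Put $V=e(U)\subseteq\A^N$. The map $e$ is a closed immersion. The scheme $V$ is defined by $F_1$ and $F_2$, together with the polynomials $T_{ij}-T_iT_j$ if $p=2$. All of these have degree at most two.

\begin{lemma}\label{lem-additive}
Over any algebraically closed extension of $k$, the image under $e$ of a line of $U$ is a coset of a closed subgroup isomorphic to $\G_a$.
\end{lemma}

\begin{proof}
This is clear for odd $p$. If $p=2$, each coordinate of $e(u+s\beta)-e(u)$ is a linear combination of $s$ and $s^2$, and hence is additive in $s$.
\end{proof}

\subsection{Jets which can be translated}

\begin{prop}\label{prop-tangent}
Assume that $q>4$. Let $x\in U(K)$ with $x'\neq0$, and let $v=e(x)$. Assume that there is an irreducible closed curve $Y\subseteq V_{\oK}$ through $v$ such that $y+\tau(v)-v\in V(R)$ for every $y\in Y(\oK)$. Then the tangent line $\{x+sx'\}$ is contained in $U_K$.
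\end{prop}

\begin{proof}
Differentiating $F_i(x)=0$ shows that $F_i(x+sx')=s^2Q_i(x')$. So we have to prove that
\begin{equation}\label{eq-goal}
Q_1(x')=Q_2(x')=0.
\end{equation}
Put $\delta=\tau(x)-x\in R^5$, and let $A\subseteq\oK^5$ be the span of the coefficients of the powers of $\varepsilon$ in $\delta$. Then $x'\in A$ and $x+\delta\in U(R)$.

If $\dim A=1$, then $\delta=\eta x'$ with $\eta\equiv\varepsilon$ modulo $\varepsilon^2$. Hence $0=F_i(x+\delta)=\eta^2Q_i(x')$, and \eqref{eq-goal} follows since $\eta^2\neq0$. From now on we assume that $\dim A\geqslant2$.

Let $b$ be the polar form of one of the defining equations of $V$. For $y\in Y(\oK)$, the four points $v$, $y$, $\tau(v)$ and $y+\tau(v)-v$ lie in $V(R)$. By \eqref{eq-polar},
\begin{equation}\label{eq-orth}
b(y-v,\tau(v)-v)=0.
\end{equation}

Suppose that $p=2$. Take $y\neq v$, and let $\beta\in\oK^5$ consist of the first five coordinates of $y-v$. Then $\beta\neq 0$. For the equation $T_{ij}-T_iT_j$, the relation \eqref{eq-orth} reads $\beta_i\delta_j=\beta_j\delta_i$. Thus $\delta\in R\beta$ and $\dim A=1$, contrary to our assumption. This settles the case $p=2$.

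Now let $p$ be odd, so that $v=x$ and $V=U$. Let $B\subseteq\oK^5$ be the span of $Y-x$. By \eqref{eq-orth},
$$b_1(A,B)=b_2(A,B)=0.$$
If $x'\in B$, then $2Q_i(x')=b_i(x',x')=0$ and we are done. Assume that $x'\notin B$. Since $b_1$ is non-degenerate, $\dim A+\dim B\leqslant5$. There are three cases, and we show that none of them occurs.

\textit{Case 1.} Assume that $\dim B=1$. Then $Y=x+B$, and $B$ defines a point $P\in\oU\cap H$ over $\oK$. By hypothesis, $F_1$ and $F_2$ vanish on $x+\delta+\beta$ for all $\beta\in B$. The space $\A^5_{\oK}/B$ parametrises the lines through $P$ which are not contained in $H$. Hence the closed immersion \eqref{eq-imm} factors through the scheme of lines on $\oU$ through $P$. This scheme has length four by Lemma \ref{lem-lines}, which contradicts $q>4$.

\textit{Case 2.} Assume that $\dim B=2$. Then $Y$ is an irreducible curve which spans the plane $x+B$, and $F_1,F_2$ vanish on it. So the restrictions of $F_1$ and $F_2$ to this plane are scalar multiples of the equation of a conic. Hence some non-zero $\oK$-linear combination $F$ of them vanishes on $x+B$. For $\beta\in B$, identity \eqref{eq-polar} gives
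$$F(x+\delta+\beta)=F(x+\delta)+F(x+\beta)-F(x)=0.$$
Let $\overline F$ be the homogenisation of $F$, a quadratic form on $\oK^6$, and let $L\subseteq H$ be the projective line defined by $B$. We have shown that \eqref{eq-imm} factors through the scheme of planes which contain $L$ and lie in the quadric $\overline F=0$.

By (b), the line $L$ avoids the singular locus of this quadric. Therefore the orthogonal complement $B^\perp\subseteq\oK^6$ with respect to $\overline F$ has dimension four. Our scheme of planes is the zero scheme of the quadratic form induced by $\overline F$ on $B^\perp/B$, inside the projective line of this two-dimensional space. The induced form is not zero, because $\overline F$ has rank at least five and so has no isotropic subspace of dimension four. The scheme thus has length two, a contradiction.

\textit{Case 3.} Assume that $\dim B=3$. Then $\dim A=2$, and $A$ is the orthogonal complement of $B$ for $b_1$. In the coordinates \eqref{eq-diag} we have $b_2(\alpha,\beta)=b_1(M\alpha,\beta)$, with $M=\mathrm{diag}(a_1,\dots,a_5)$. As $b_2(A,B)=0$, we get $MA\subseteq A$. The $a_j$ are distinct, so $A$ is a coordinate plane, and $Q_1,Q_2$ have no common non-trivial zero on $A$. Thus $U\cap(x+A)$ is the intersection of two plane conics with no common point at infinity, and it is finite of length four. It contains the image of the closed immersion $x+\delta:\Spec R\to\A^5_{\oK}$. This again contradicts $q>4$.
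\end{proof}

\section{Proof of Theorem 1.2}\label{sec-main}

We keep the notation of Construction \ref{const-lang}. Let $\rho_1:X_1^\circ\to U$ be the finite \'etale cover. We first find all rational curves, and then join general points by chains.

\begin{prop}\label{prop-curves}
The rational curves of $X_1$ which meet $X_1^\circ$ are exactly the closures of the connected components of $\rho_1^{-1}(\ell)$, where $\ell$ runs through the lines of $U$.
\end{prop}

\begin{proof}
These components are rational by Lemma \ref{lem-additive} and Lemma \ref{lem-coset}.

Conversely, take a rational curve which meets $X_1^\circ$, and identify its function field with $K$. Its generic point is a vector $z\in K^N$ whose coordinates generate $K$ over $k$. In particular $z'\neq0$. We have $z^q-z=e(x)$ for some $x\in U(K)$. Since $e(x)'=-z'\neq0$, we get $x'\neq0$.

By Theorem \ref{thm-jets} with $d=2$, the hypothesis of Proposition \ref{prop-tangent} is satisfied. So the tangent line $\{x+sx'\}$ defines a $K$-point of the surface of lines on $\oU$. An abelian surface contains no rational curve, hence this point is defined over $k$. In other words, there is a line $\ell\subseteq U$ with $x\in\ell(K)$. The part of the given curve in $X_1^\circ$ is then an irreducible component of the smooth curve $\rho_1^{-1}(\ell)$.
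\end{proof}

\begin{lemma}\label{lem-chain}
Let $Z$ be a proper variety, let $Z^\circ\subseteq Z$ be a dense open subset, and let $\rho:Z^\circ\to U$ be finite, \'etale and surjective. Assume that over every algebraically closed extension of $k$, the components of the preimages of lines are rational. Then a generic pair of $Z$ is joined by a chain of three rational curves, whose nodes lie over the generic point of $Z$.
\end{lemma}

\begin{proof}
Let $E$ be an algebraic closure of $k(Z)$, let $P_0\in Z^\circ(E)$ be the corresponding point, and put $u_0=\rho(P_0)$. By (a), four distinct lines pass through $u_0$. Choose three of them, with direction vectors $\beta_1,\beta_2,\beta_3$. These form a basis of the tangent space at $u_0$, by Lemma \ref{lem-lines}.

Let $S=E[[s_1,s_2,s_3]]$, with maximal ideal $\mathfrak m$. The universal line is \'etale over $\oU_0$. So for every $u\in U(S)$ reducing to $u_0$ and for each $j$, Hensel's lemma gives a line of $U_S$ through $u$ with a direction vector $\beta_j(u)\equiv\beta_j$ modulo $\mathfrak m$. Define points of $U(S)$ by
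$$u_j=u_{j-1}+s_j\beta_j(u_{j-1}),\qquad j=1,2,3.$$
Then $u_3\equiv u_0+\sum s_j\beta_j$ modulo $\mathfrak m^2$. Hence $u_3$ identifies $S$ with the completed local ring of $U_E$ at $u_0$. In particular, it sends the generic point of $\Spec S$ to the generic point of $U_E$.

Now work over an algebraic closure of the fraction field of $S$. Suppose that $P_{j-1}$ is a point of $Z^\circ$ over $u_{j-1}$. The preimage of the line joining $u_{j-1}$ and $u_j$ has a component through $P_{j-1}$. This component is rational and surjects onto the line. Choose a point $P_j$ on it over $u_j$.

The point $P_3$ lies over the generic point of $U_E$. Since $Z^\circ_E$ is irreducible and finite over $U_E$, it lies over the generic point of $Z_E$. Therefore $(P_0,P_3)$ is a generic pair. Finally, $u_1$ and $u_2$ specialise to $u_0$, so they lie over the generic point of $U$. Hence $P_1$ and $P_2$ lie over the generic point of $Z$.
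\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Lemma \ref{lem-chain} applies to $X_1$, by Lemma \ref{lem-additive} and Lemma \ref{lem-coset}. Thus $X_1$ is rationally chain connected and its fundamental group is finite. Its universal cover $X$ is a smooth simply connected projective threefold. Let $\rho:X^\circ\to U$ be the induced finite \'etale cover.

Since $\p^1$ is simply connected, every component of the preimage in $X$ of a rational curve of $X_1$ is rational. So Lemma \ref{lem-chain} applies to $X$ as well, and this proves (1).

The image in $X_1$ of a rational curve of $X$ is rational. By Proposition \ref{prop-curves}, the rational curves of $X$ which meet $X^\circ$ are therefore the closures of the components of the curves $\rho^{-1}(\ell)$. These curves are smooth. Hence the rational curves through a point $P\in X^\circ$ correspond bijectively to the lines of $\oU$ through $\rho(P)$. By Lemma \ref{lem-lines} there are at most four such lines, and there are exactly four if $\rho(P)\in\oU_0$. This proves (2). Four curves are not dense in a threefold, so $X$ is not rationally connected.
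\end{proof}

\begin{exmp}
Let $p$ be odd, let $q>160$, let $a_1,\dots,a_5\in k$ be distinct and let $c\in k$ be general. Then we can take for $X_1^\circ$ any component of the threefold in $\A^5$ defined by
$$\sum_{j=1}^5(z_j^q-z_j)^2=1,\qquad \sum_{j=1}^5\big(a_j(z_j^q-z_j)^2+(z_j^q-z_j)\big)=c.$$
Indeed, put $F_1=\sum x_j^2-1$ and $F_2=\sum(a_jx_j^2+x_j)-c$. Up to a constant, the discriminant of the homogenisation of $F_2-\mu F_1$ is
$$\prod_j(a_j-\mu)\cdot\Big(\mu-c-\frac14\sum_j\frac1{a_j-\mu}\Big),$$
which has six distinct roots for general $c$. So $\oU$ is smooth. The universal line is an integral variety of degree four over $\oU$, hence it is separable over $\oU$, and (a) holds. The only points of $H$ which could be singular on a member of the pencil are the five coordinate points. The linear terms of $F_2$ exclude them, so (b) holds.
\end{exmp}

\section{Proof of Theorem 1.4}\label{sec-quot}

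We use the notation of Construction \ref{const-quot}. We begin with the cotangent bundle of $D$.

\begin{lemma}\label{lem-D}
The scheme $D$ is a smooth unirational surface, and $\Omega^1_D=\sL_1\oplus\sL_2$ with
$$\sL_1\cong\sO_D(-2,q),\qquad\sL_2\cong\sO_D(q,-2).$$
The involution $\sigma$ exchanges $\sL_1$ and $\sL_2$.
\end{lemma}

\begin{proof}
The differentials of the two equations are $\sum y_i^q\,dx_i$ and $\sum x_i^q\,dy_i$. On $D$ they define subbundles
$$\sO_D(-1,-q)\subseteq \mathrm{pr}_1^*\Omega^1_{\p^2},\qquad \sO_D(-q,-1)\subseteq \mathrm{pr}_2^*\Omega^1_{\p^2}.$$
Hence $D$ is a smooth surface, and $\Omega^1_D$ is the direct sum of the two quotient line bundles. We obtain their classes by taking determinants. The surface is connected since it is a complete intersection of ample divisors. The formula $u\mapsto(u^q,\,u\times u^{q^2})$, where $\times$ is the cross product, defines a dominant rational map $\p^2\dashrightarrow D$.
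\end{proof}

\begin{lemma}\label{lem-height}
Let $B$ be a smooth projective curve of genus $g$. Let $f=(x,y):B\to D$ be a morphism with $df\neq0$ such that $x^*\sO(1)$ and $y^*\sO(1)$ have the same degree $d$. Then $(q-2)d\leqslant2g-2$.
\end{lemma}

\begin{proof}
One of the line bundles $f^*\sL_i$ has a non-zero map to $\Omega^1_B$. Both have degree $(q-2)d$.
\end{proof}

\begin{prop}\label{prop-equiv}
Let $B\to\p^1$ be a separable double cover, with $B$ smooth, projective and connected, and let $\iota_B$ be its involution. Then every morphism $f:B\to D$ with $f\circ\iota_B=\sigma\circ f$ is constant, with value in $\Gamma$.
\end{prop}

\begin{proof}
If $f$ is constant, its value is fixed by $\sigma$. Suppose that it is not constant. If $df=0$, then $f$ factors through the relative Frobenius $B\to B^{(p)}$. The curve $B^{(p)}$ is again a separable double cover of a rational curve, and the induced map is equivariant of smaller degree. So we may assume that $df\neq0$.

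Write $f=(x,y)$. Since $y=x\circ\iota_B$, both components have the same degree $d>0$. If $f(B)\subseteq\Gamma$, then $f$ factors through $B/\iota_B=\p^1$. This is impossible because $\Gamma$ is a smooth plane curve of degree $q+1$. Hence some minor $x_iy_j-x_jy_i$ is a non-zero section of a line bundle of degree $2d$ on $B$. It vanishes on the fixed scheme of $\iota_B$.

At a fixed point with local parameter $s$, the fixed scheme has length $\mathrm{ord}(\iota_B^*s-s)$. This is the exponent of the different, also when $p=2$, see \cite[Ch. IV, Prop. 4]{Ser79}. By the Hurwitz formula the fixed scheme has total length $2g+2$, where $g$ is the genus of $B$. Thus $2g+2\leqslant2d$. Together with Lemma \ref{lem-height}, this gives
$$(q-2)d\leqslant2g-2\leqslant2d-4,$$
which contradicts $q\geqslant4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quot-thm}]
Outside the branch locus of $C\to\p^1$, the fibration $\pi$ is smooth and its geometric fibres are isomorphic to $D$. They are unirational by Lemma \ref{lem-D}.

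Take a rational curve of $X'$ which dominates $\p^1$, and let $M$ be its function field. The \'etale $M$-algebra $M\otimes_{k(\p^1)}k(C)$ is a field. Otherwise $k(C)$ would embed in $M$, while $C$ has positive genus. So it is the function field of a separable double cover $B$ of a rational curve. The generic fibre of $\pi$ is the twist of $D$ by $k(C)/k(\p^1)$ and $\sigma$. Therefore its $M$-points correspond to the morphisms $f:B\to D$ with $f\circ\iota_B=\sigma\circ f$. By Proposition \ref{prop-equiv}, the morphism given by our curve is a constant $\gamma\in\Gamma$. The curve is thus $s_\gamma$.

The sections $s_\gamma$ lie in a surface. So all rational curves through a general point lie in its fibre, and $X'$ is not rationally connected. On the other hand, each point of a generic pair is joined to a fixed section $s_\gamma$ by rational curves in its own fibre. Hence $X'$ is rationally chain connected.

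Finally assume that $p$ is odd. The fixed locus of $\sigma$ is the smooth divisor $\Gamma$, so $D/\sigma$ is smooth. The line bundle $\sL_1\otimes\sL_2\subseteq(\Omega^1_D)^{\otimes2}$ is isomorphic to $\sO_D(q-2,q-2)$. It has a non-zero section $\omega$ which vanishes to order at least two along $\Gamma$: multiply the square of a non-zero minor $x_iy_j-x_jy_i$ by a non-zero section of $\sO_D(q-4,q-4)$. The form $\theta=\omega+\sigma^*\omega$ is invariant. It is not zero since $\sigma^*\omega$ lies in the other summand $\sL_2\otimes\sL_1$.

Near a point of $\Gamma$, choose local parameters $u,s$ with $\sigma^*u=u$ and $\sigma^*s=-s$. Then $u,s^2$ are local parameters on $D/\sigma$. The forms $s\,du$ and $s\,ds$ are regular combinations of $du$ and $d(s^2)$. Since $\theta$ is divisible by $s^2$, it is a section of the pull-back of $(\Omega^1_{D/\sigma})^{\otimes2}$, and being invariant it descends to $D/\sigma$. Its pull-back under the separable surjective morphism $X'\to D/\sigma$ is a non-zero section of $(\Omega^1_{X'})^{\otimes2}$.
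\end{proof}

\begin{rem}
If $p$ is odd, Construction \ref{const-quot} does not need resolution of singularities. Blow up $D\times C$ along the product of $\Gamma$ with the fixed points of $\iota$. The involution then fixes exactly the exceptional divisor, and we can take the quotient for $X'$.
\end{rem}

\begin{rem}
Koll\'ar \cite{Kol99} proved that on a smooth projective separably rationally connected variety over a local field, every rational point lies on a very free rational curve defined over that field. Without separability there may be no rational curve at all over the ground field. Let $M$ be any field of characteristic $p$ with a separable quadratic extension, for example $\mathbb F_p((t))$ or its perfect closure. Let $D_M$ be the twist of $D$ by this extension and $\sigma$. It is smooth and geometrically unirational. It has a rational point, since on $\mathbb F_p$-points the equation of $\Gamma$ is $\sum x_i^2=0$. A non-constant $M$-morphism $\p^1\to D_M$ would give, over an algebraic closure, a map $(x,y)$ whose components are conjugate and hence have the same degree. After removing Frobenius factors, this contradicts Lemma \ref{lem-height} with $g=0$.
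\end{rem}

\end{document}
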